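# Statistical determinism and loss of compactness in the vanishing viscosity limit of conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, strictly hyperbolic system of four conservation laws in one space dimension, with a strictly convex entropy, and an initial datum of bounded variation for which the vanishing viscosity method fails. The viscous solutions are uniformly bounded, but no sequence of them converges almost everywhere, and their weak limit is not a weak solution. The whole family nevertheless converges to an explicit Young measure, which has no atoms in an open cone. This measure is determined by the physical measure of a chaotic map that governs the reflection of waves between two shocks.

## 1. Introduction

Consider a system of $n$ conservation laws regularized by viscosity,
$$U_t+\Phi(U)_x=\varepsilon U_{xx},\qquad U(0,x)=U_0(x),\qquad x\in\mathbb R.\tag{1.1}$$
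Suppose that $D\Phi$ has real distinct eigenvalues and that the inviscid system has a strictly convex entropy. If the solutions $U^\varepsilon$ remain bounded, a subsequence *generates a Young measure* $\nu$. This means that $\Xi(U^\varepsilon)\rightharpoonup\langle\nu_{t,x},\Xi\rangle$ weakly-$*$ for every continuous $\Xi$. The measure solves the inviscid system in DiPerna's measure-valued sense [6].

To obtain an ordinary weak solution, one tries to show that $\nu$ is a Dirac mass. This is known for data of small total variation [1] and, by compensated compactness, for scalar laws and large classes of $2\times2$ systems [5, 17]. For larger systems with large data, compactness of bounded viscous solutions is a long-standing open problem; see [2, 4] for the state of the theory.

We show that compactness fails in general. The idea comes from the work of Drivas, Mailybaev and Raibekas on non-Lipschitz ordinary differential equations [7]. At a scale-invariant singularity, removing a regularization amounts to running a renormalized system for an infinite time. If that system converges to equilibrium, a small absolutely continuous uncertainty grows into its physical measure. Here the singularity is the jump of a Riemann datum, and the physical measure appears as the local statistics of a single solution.

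### 1.1. Model

Let $U=(v,u)$ with $v=(v_1,v_2)$ and $u=(p,q)$. For a large constant $R$, put $\sigma=(R-1)/(R+1)$ and
$$\Phi=\big(\gamma_1(v_1),\,\gamma_2(v_2),\,G_0+E\big),\qquad G_0=\big(p+2R\alpha(v_1)q,\ -q-2\beta(v_2)F(p)\big).\tag{1.2}$$
The functions $\alpha,\beta$ are smooth with values in $[0,1]$. We take $\alpha=0$ below $0.7$ and $\alpha=1$ above $0.8$, and $\beta=1$ below $0.2$ and $\beta=0$ above $0.3$. The small term $E(v,u)$ serves only to produce an entropy. The datum is
$$v_1=v_2=\mathbf 1_{x<0},\qquad p=0,\qquad q=j(x),\tag{1.3}$$
where $j$ vanishes for $x\le0$.

When $\varepsilon=0$, the fields $v_1$ and $v_2$ have shocks of speeds $s_1=-\sigma$ and $s_2=0$. Between the shocks, $p$ and $q$ travel with speeds $1$ and $-1$. The Rankine–Hugoniot conditions express $u$ through one function $z$, with $z(s)=0$ for $s\le0$. Writing $X=z(t-x)$ and $Y=z(R(t+x))$, we have
$$u=\begin{cases}(-RY,\ Y),&x<-\sigma t,\\ (X,\ Y),&-\sigma t<x<0,\\ (X,\ j(t+x)-F(X)),&x>0,\end{cases}\tag{1.4}$$
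and
$$z(Rt)=F(z(t))+j(t).\tag{1.5}$$
Viscosity disturbs this recursion at times $t\sim\varepsilon$. The number of iterations between those times and $t=1$ diverges as $\varepsilon\to0$.

### 1.2. Assumptions

**(i) On the flux.** Let $\kappa=(1-\sigma)/10$.

(a) The map $F:\mathbb R\to[-4,1]$ is the extension of the logistic map $4z(1-z)$ described in Section 3. With $m=\sup|F'|\ge8$, we fix $R\ge m^{20}$.

(b) The smooth function $\gamma_i(v)-s_iv$ vanishes at $0$ and $1$, and is at most $-\kappa v(1-v)/2$ on $[0,1]$. Moreover, $|\gamma_i'-s_i|\le3\kappa$ on $[-0.1,1.1]$.

(c) $E=E^-(v_1,u)+E^+(v_2,u)$ is smooth. The term $E^-$ vanishes unless $v_1\in[0.6,0.9]$, and $E^+$ vanishes unless $v_2\in[0.1,0.4]$. Both vanish at $u=0$, and $|E^\pm|+|\partial_uE^\pm|\le e\le1$.

**(ii) On the datum.** Let $t_k=R^{-2^k}$, and divide $I_k=[t_k,Rt_k]$ into $4^k$ equal cells. Fix a smooth function $0\le\psi\le1$ that is positive exactly on $(0,1)$, and let $\psi_{k,i}$ be its affine copy on the $i$-th cell of $I_k$. Set
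$$j=\sum_{k\ge k_0}16^{-k}\sum_{i=1}^{4^k}\theta_{k,i}\,\psi_{k,i}.\tag{1.6}$$
The coefficients $\theta_{k,i}\in[0,1]$ are independent, with a common density of bounded variation. The function $j$ does not depend on $\varepsilon$. It is continuous, compactly supported and smooth away from the origin, and its total variation is $O(4^{-k_0})$.

### 1.3. Formulation of the main result

Let $d\mu=dz/\big(\pi\sqrt{z(1-z)}\big)$ be the invariant arcsine law of the logistic map on $[0,1]$. Put $\mu_s=\delta_0$ for $s\le0$, and
$$\mu_s=\lim_{n\to\infty}(F_1\circ\cdots\circ F_n)_*\mu,\qquad F_i=F+j(R^{-i}s),\qquad s>0.\tag{1.7}$$
Define $\nu_{t,x}$ as the law of $(v,u)$, where $v_i=\mathbf 1_{x<s_it}$ and $u$ is given by (1.4) with independent $X\sim\mu_{t-x}$ and $Y\sim\mu_{R(t+x)}$.

**Theorem 1.1 (Loss of compactness).** *One can choose $\gamma_1,\gamma_2,E$ so that (1.2) is strictly hyperbolic and has a strictly convex entropy on an open convex set $\mathcal O\subset\mathbb R^4$, and so that the following holds for every large $k_0$. The solutions of (1.1), (1.3) are global and stay in one compact subset of $\mathcal O$ for all $\varepsilon>0$. For almost every realization of $j$:*

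*(i) the whole family $U^\varepsilon$ generates $\nu$ as $\varepsilon\to0$;*

*(ii) $\nu_{t,x}$ has no atoms for $|x|<t$, so no sequence $U^{\varepsilon_n}$ with $\varepsilon_n\to0$ converges almost everywhere;*

*(iii) the weak-$*$ limit of $U^\varepsilon$ is not a weak solution of $U_t+\Phi(U)_x=0$.*

*As $k_0\to\infty$, the measure $\nu$ converges weakly to the self-similar measure obtained by setting $j=0$ and $\mu_s=\mu$ for $s>0$. This limit does not depend on $\psi$ or on the law of the coefficients.*

Randomness is used only to select the datum. Once a typical $j$ is fixed, (i)–(iii) are statements about one deterministic Cauchy problem with $BV$ data.

The last assertion concerns the Riemann problem $j=0$, whose viscous solutions have $u\equiv0$. Perturbations of this problem that are arbitrarily small in $BV$ select a universal measure-valued solution that is not a Dirac mass.

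### 1.4. Oscillations in hyperbolic conservation laws

Linearly degenerate fields can transport oscillations that are already present in a sequence of data [15]. In Theorem 1.1 the datum is fixed, and the oscillations are created by the equation.

Several parts of the mechanism have precedents. Amplification of waves between large shocks is the known obstruction to $BV$ stability of shock patterns [12, 14]. Jenssen [11] used trapped waves to produce blowup. Sharkovsky, Maistrenko and Romanenko [16] studied recursions like (1.5), which arise from nonlinear boundary conditions and generate oscillations at large times. In our setting the reflecting boundaries are shocks of the solution, and scale invariance places infinitely many reflections before any positive time.

Convex integration gives non-unique solutions of one-dimensional systems [3], but does not identify the viscous limit. In two dimensions, Fjordholm, Käppeli, Mishra and Tadmor [8] found numerically that randomly perturbed Euler flows converge to non-Dirac measure-valued solutions that are insensitive to the perturbation. Theorem 1.1 proves a statement of this kind for a one-dimensional system.

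To our knowledge, this is the first example of non-compactness of bounded viscous solutions from a fixed datum for a strictly hyperbolic one-dimensional system with a convex entropy. The system is designed for the purpose and is not genuinely nonlinear. We make no claim about gas dynamics, and the case $n=3$ is left open.

### 1.5. Structure of the paper

Section 2 states the estimates for viscous solutions. Section 3 describes the chaotic map, and Section 4 supplies the entropy. The proofs are given in Section 5.

## 2. Regularized solutions

The scaling $(t,x)\mapsto(t,x)/\varepsilon$ reduces (1.1) to $\varepsilon=1$ and replaces $j$ by $j(\varepsilon\,\cdot)$. In this section $\varepsilon=1$ and (a)–(c) hold. Since $G_0+E$ is globally Lipschitz in $u$, solutions exist globally and are unique.

We call $j$ *admissible* if it is continuous, vanishes for $x\le0$, and satisfies
$$|j|\le\delta_0,\qquad |xj'(x)|\le1.$$
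Here $\delta_0$ is fixed in Proposition 2.2. The admissible class is scale invariant, and it contains every function (1.6) once $k_0$ is large.

**Proposition 2.1.** *We have $0\le v_1\le v_2\le1$. With $W=40/\kappa$, we have $v_i\le0.05$ for $x-s_it\ge W$, and $v_i\ge0.95$ for $x-s_it\le-W$.*

Thus $E$, and the transitions of $\alpha$ and $\beta$, are confined to two layers of fixed width.

**Proposition 2.2 (Renormalized dynamics).** *There are $\rho,\delta_0>0$, depending only on $F$ and $R$, such that $|u|\le\rho$ for every admissible $j$. There is also a bounded function $z$, vanishing for $t\le0$, such that as $t\to\infty$*
$$z(Rt)=F(z(t))+j(t)+O(t^{-1/10}).\tag{2.1}$$
*For each $\delta>0$, formula (1.4) holds with error $O(t^{-1/10})$ at points with $|x|\le t/\delta$ whose distance from $-t,-\sigma t,0,t$ is at least $\delta t$. All bounds are uniform in $j$.*

**Proposition 2.3 (Dependence on the datum).** *There is $e_0>0$, depending only on $F$ and $R$, such that the following holds when $e\le e_0$. For some constants $C,C_*,V$, any two solutions $u,\hat u$ with admissible data $j,\hat\jmath$ satisfy*
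$$\|u(t)-\hat u(t)\|_\infty\le C(1+t)^{C_*}\|j-\hat\jmath\|_\infty.\tag{2.2}$$
*If $j=\hat\jmath$ on $(-\infty,L]$, then*
$$|u-\hat u|(t,x)\le C\exp(Vt-L)\qquad\text{for }x\le0.\tag{2.3}$$

## 3. Convergence to equilibrium for the logistic map

Viscous errors can push $z$ out of $[0,1]$. We therefore extend the logistic map so that escaping orbits return. Choose a smooth $F:\mathbb R\to[-4,1]$, constant near $\pm\infty$, with the following properties:

- $F(z)=4z(1-z)$ on $[-1/2,3/2]$, and $F([-5,-2])\subset[0,1]$.
- On $[-5,-1/2]$ the only critical point is a minimum $z_*$.
- $|F'|\ge4$ at points of $[-5,-1/2]$ where $-2\le F\le0$.

For example, moving left from $-1/2$, let $F$ reach its minimum near $-0.6$. Then let it rise with $F'=-5$ from $F(-1)=-2$ to $F(-1.4)=0$, and keep rising while staying below $1$.

**Proposition 3.1.** *(i) As $n\to\infty$, $\|F^n_*\lambda-\mu\|_{TV}\to0$. The convergence is uniform over probability measures $\lambda$ on $[-5,3/2]$ whose density has variation at most $n^5$ on $\mathbb R$.*

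*(ii) The limit (1.7) exists in total variation, uniformly in $j$ and locally uniformly in $s>0$. It is absolutely continuous, and*
$$\|\mu_s-\mu\|_{TV}\le C\sum_{k\ge k_0,\ t_k\le s}4^{-k}.$$

## 4. Convex entropy

The estimates of Section 2 are insensitive to the form of the flux inside the layers. We use this freedom to obtain an entropy. The construction combines Godunov's potentials [9] with a corrugation in the spirit of Nash [13].

**Proposition 4.1.** *Given $\rho,e>0$, there are $\gamma_1,\gamma_2,E$ satisfying (b) and (c) such that (1.2) is strictly hyperbolic and has a strictly convex entropy on*
$$\mathcal O=\{v\in(-0.1,1.1)^2:\ v_1<v_2+0.1\}\times\{|u|<2\rho\}.$$

## 5. Proofs

In Sections 5.1–5.3 we take $\varepsilon=1$. There, $C$ depends only on $F$ and $R$ unless indicated otherwise, and $C_\rho$ may also depend on $\rho$.

### 5.1. Proof of Proposition 2.1

By the maximum principle, $v_i$ takes values in $[0,1]$ and is nonincreasing in $x$. Since $\gamma_1'<\gamma_2'$, the function $v_2$ is a supersolution of the equation for $v_1$. Hence $v_1\le v_2$.

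Let $y=x-s_it$ and $\Pi(t,y)=\int_y^\infty v_i$. Then
$$\Pi_t=\Pi_{yy}+\tilde\gamma(-\Pi_y),\qquad \tilde\gamma(v)=\gamma_i(v)-s_iv.$$
With $\lambda=\kappa/2$, assumption (b) shows that $\lambda^{-1}\log(1+\exp(-\lambda y))$ is a stationary supersolution. It lies above $\Pi(0,\cdot)$, so $\Pi(t,0)\le\lambda^{-1}\log2$. Conservation gives $\int_{-\infty}^0(1-v_i)\,dy=\Pi(t,0)$. The bounds now follow from monotonicity. ∎

### 5.2. Proof of Proposition 2.2

**Step 1: kernel bounds.** Let $H$ be the heat kernel. For $c$ in a compact subset of $(0,\infty)$, put
$$\mathcal I_l(d)=\int_0^\infty|\partial_y^lH(r,d-cr)|\,dr.$$
We have $\mathcal I_0\le1/c$, with equality for $d\ge0$. The Gaussian bounds on $H$ give
$$\mathcal I_1\le C,\qquad \mathcal I_l\le Cd^{-l/2}\ \ (d\ge1),\qquad \mathcal I_l\le C\exp(-|d|/C)\ \ (d\le-1).\tag{5.1}$$
For $d\ge1$, the probability measure $cH(r,d-cr)\,dr$ has mean distance $O(\sqrt d)$ from $d/c$.

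We apply these bounds to the operator $\partial_t-b\partial_y-\partial_y^2$. Consider a source of density at most one per unit time on the line $y=y_0+\xi s$, with $0\le\xi\le2$. It contributes at most $\mathcal I_l(y_0+\xi t-y)$, with $c=b+\xi$, to the $l$-th derivative of the solution at $(t,y)$.

**Step 2: incoming and outgoing fields.** Write $p=P+p^\circ$ and $q=Q+q^\circ$, where $p^\circ,q^\circ$ have zero data and solve
$$(\partial_t+\partial_x-\partial_x^2)p^\circ=-\partial_xE_1^+,\qquad(\partial_t-\partial_x-\partial_x^2)q^\circ=-\partial_xE_2^-.$$
The following notation treats both shocks at once.

| Shock | $y$ | incoming $f=\bar f+f^\circ$ | outgoing $g$ | $a$ | $b$ | $h(f)$ | $g(0,\cdot)$ |
|---|---|---|---|---|---|---|---|
| right | $x$ | $P+p^\circ$ | $Q$ | $1$ | $1$ | $-2F(f)$ | $j$ |
| left | $-x-\sigma t$ | $Q+q^\circ$ | $P$ | $1-\sigma$ | $1+\sigma$ | $-2Rf$ | $0$ |

The outgoing field of each shock is the field $\bar f$ of the other. By Proposition 2.1,
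$$(\partial_t-b\partial_y-\partial_y^2)g=-\partial_yS,$$
where $S=h(f)$ for $y\ge W$ and $S=0$ for $y\le-W$. At the right shock $|S|\le9$. At the left shock $|S|\le2R|q|+1$.

The operator $\partial_t+a\partial_y-\partial_y^2$ annihilates $f$ in $y>W$ and $\bar f$ in $y>W-\sigma t$. Both have zero data for $y>0$. From (5.1),
$$|f^\circ|\le Ce,\qquad|\partial_y^lf^\circ|\le Ce\,|y|^{-(l+1)/2}\quad(|y|\ge W+1).\tag{5.2}$$

Suppose $|u|\le\rho$. Interior estimates, on parabolic cylinders that follow the characteristics, give a time $T_0=T_0(R)$ such that
$$|\partial_y^l\bar f|\le C_\rho t^{-l/2}\qquad(y\ge0,\ t\ge T_0).\tag{5.3}$$
They also bound the derivatives of $f$ and $\bar f$ in $y\ge W+1$, down to $t=0$.

In $y>W$ we may compare $f$ and $\bar f$ with multiples of $\exp(\lambda^2t-\lambda(y-W-at))$, for any $\lambda\ge0$. Together with interior estimates, this gives
$$|f_y|+|\bar f_y|\le C_\rho\exp(-y/8)\qquad\text{for }y\ge\max(2t,W+1).\tag{5.4}$$
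For large $t$ it also gives the bound $C_\rho\exp(-(y-at)^2/Ct)$ when $y-at\ge t^{4/5}$.

**Step 3: the reflection identity.** Fix a smooth nondecreasing $\chi_0$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For $D\ge W+1$, put $\chi=\chi_0(y/D)$ and $\varphi=\chi h(f)$. Then
$$(\partial_t+a\partial_y-\partial_y^2)\varphi=(a\chi'+\chi'')h(f)-2\partial_y(\chi'h(f))-\chi h''(f)f_y^2.$$
Since $a+b=2$, the incoming and outgoing operators differ by $2\partial_y$. Hence
$$g=g^0+\frac\varphi2+\mathcal K\Big[-\frac a2\chi'h(f)-\frac12\chi''h(f)+\frac12\chi h''(f)f_y^2+\partial_yB\Big].\tag{5.5}$$
Here $g^0$ is the free evolution of $g(0,\cdot)$, and $\mathcal K$ is the outgoing Duhamel operator. The function $B=\chi'h(f)+\varphi-S$ is supported in $-W\le y\le2D$ and is bounded by $C\sup|S|$.

**Step 4: bootstrap and the bound on $u$.** Assume that $|u|\le\rho$ on $[0,T]$ and that
$$|\bar f_y|\le\mathcal N|at-y|^{-3/5}\qquad(y\ge0,\ T_0\le t\le T),\tag{5.6}$$
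with $\mathcal N=1$ at the right shock and $\mathcal N=2m$ at the left one. We choose first $\rho$, then a large time $T_1$, and finally $\delta_0$.

Duhamel's formula and Gronwall's inequality give $|u|\le C(T_1)\delta_0$ on $[0,T_1]$. Estimates (5.3) and (5.4) are linear in $\sup|u|$, so both hypotheses hold strictly on $[0,T_1]$ when $\delta_0$ is small. It remains to improve them for $T\ge T_1$. The corresponding suprema are continuous in $t$ by (5.4).

The quadratic term in (5.5) is present only at the right shock. Interpolating between (5.3) and (5.6), we obtain for $s\ge T_0$ and $D\le y\le2s$
$$f_y^2(s,y)\le Cy^{-2}+C_\rho s^{-23/20}|1-y/s|^{-9/10}.\tag{5.7}$$
The last term is a superposition of sources on the rays $y=\xi s$, $0\le\xi\le2$. Their densities are $C_\rho s^{-3/20}|1-\xi|^{-9/10}$, which is integrable in $\xi$. For $y\ge2s$ we use (5.4).

Take $D=W+1$ in (5.5) and apply Step 1, treating the times $s\le T_1$ separately. This gives
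$$|Q|\le C+C_\rho T_1^{-3/20}+C(\rho,T_1)\delta_0^2.$$
For $T_1$ large and $\delta_0$ small, we get $|q|\le C_1$, with $C_1$ independent of $\rho$. At the left shock $h''=0$, so (5.5) gives $|p|\le C(C_1+1)=:C_2$. We fix $\rho=2(C_1+C_2)$, which improves the first hypothesis.

**Step 5: the field away from a shock.** Let $t\ge T_1$, take $D=t^{1/3}$, and put $\ell=bt+y$. Suppose that $\ell\ge t^{4/5}$ and $y\le-\delta t$. The implied constants below depend on $\rho$ and $\delta$.

Source points $(s,y')$ with $|bs+y'-\ell|\ge t^{11/20}$ contribute $O(t^{-10})$ to $g$ and $g_y$. Among the remaining points, those with $y'\ge2s$ are negligible by (5.4). We may therefore assume $s\ge t^{4/5}/C$.

Every source line is at distance $d\ge t/C$ from $(t,y)$. By (5.1), (5.2) and (5.7), the terms of (5.5) contribute to $g$ as follows:

- Replacing $f$ by $\bar f$ in the first term costs $O(D^{-1/2})$.
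- The $\chi''$ term is $O(D^{-1})$.
- The quadratic term is $O(D^{-1}+t^{-3/25})$.
- The term $\partial_yB$ is $O(Dt^{-1/2})$.

Differentiating in $y$ multiplies each bound by $t^{-1/2}$. Hence
$$g=g^0+\int\chi'(y_0)\,\Theta(t,y;y_0)\,dy_0+O(t^{-3/25}),\tag{5.8}$$
and the derivative of the error is $O(t^{-31/50})$. Here
$$\Theta=\int_0^tH\big(t-s,\,y-y_0+b(t-s)\big)\vartheta(s)\,ds,\qquad\vartheta(s)=-\frac a2h(\bar f(s,y_0)).$$

Since $\vartheta(0)=0$, the derivative $\Theta_t$ is the same integral with $\vartheta'$ in place of $\vartheta$. Also $b\Theta_y=\Theta_t-\Theta_{yy}$ and $\Theta_{yy}=O(t^{-1})$.

The relevant times are $s=(1+o(1))\ell/b$, where $\bar f_s=-a\bar f_y+O(t^{-4/5})$ by (5.3). Admissibility gives $g^0_y=O(1/\ell)$. Using (5.6), $\mathcal I_0\le1/b$ and $\ell\le2t$, we obtain
$$|g_y|\le\Big[\frac{a^2}{2b^2}\Big(\frac ba\Big)^{3/5}\sup|h'|\;\mathcal N+o(1)\Big]\ell^{-3/5}\qquad(t\to\infty).\tag{5.9}$$

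At the right shock the bracket is $m+o(1)<2m$. At the left shock $b/a=R$, and the bracket is $2mR^{-2/5}+o(1)<1$. In the coordinates of the other shock, $\ell$ is exactly the quantity $at-y$, and $y\le-\sigma t$ is exactly the region $y\ge0$. Thus (5.9), with $\delta=\sigma$, improves (5.6) for $\ell\ge t^{4/5}$.

For $|\ell|\le t^{4/5}$, estimate (5.3) improves (5.6) because $t^{-1/2}|\ell|^{3/5}\le t^{-1/50}$. For $\ell\le-t^{4/5}$, the Gaussian bound after (5.4) does so. This closes the bootstrap for large $T_1$.

**Step 6: the recursion.** Suppose in addition that $\ell\ge\delta t$. At the relevant source points, $|\bar f_s|+|\bar f_y|=O(t^{-3/5})$. The kernel has mass $1/b+O(t^{-10})$ and mean width $O(\sqrt t)$. So (5.8) gives
$$g(t,y)=g(0,\ell)-\frac a{2b}\,h\big(\bar f(\ell/b,0)\big)+O(t^{-1/10}).\tag{5.10}$$

For $\delta t\le y\le t/\delta$, the sources in $[-W,2D]$ are exponentially small by (5.1). The quadratic term is $O(t^{-3/25})$ as before. In this region, therefore,
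$$g(t,y)=g(0,\ell)+\tfrac12h(f(t,y))+O(t^{-1/10}).\tag{5.11}$$

Set $z(t)=P(t,0)$. Applying (5.10) at the left shock and then at the right shock gives
$$z(Rt)=Q\Big(\frac{Rt}{1+\sigma},-\frac{\sigma Rt}{1+\sigma}\Big)+O(t^{-1/10})=j(t)+F(z(t))+O(t^{-1/10}).$$
This is (2.1). Formula (1.4), with the stated error, follows from (5.10), (5.11) and (5.2). Ahead of the fronts $x=\pm t$ we use the Gaussian barrier of Step 2. ∎

### 5.3. Proof of Proposition 2.3

Tildes denote differences between the two solutions. Since $\rho$ is now fixed, we absorb it in $C$.

The weight $\omega=\exp(-\max(x,0))$ satisfies $\omega(x)\le\omega(x')\exp|x-x'|$. Duhamel's formula and the singular Gronwall inequality give
$$\|\omega\tilde u(t)\|_\infty\le C\exp(Vt)\|\omega\tilde\jmath\|_\infty.$$
This proves (2.3). Without the weight, the same argument proves (2.2) on bounded time intervals.

Let $T$ be large and put $\Delta(T)=\sup_{t\le T}\|\tilde u(t)\|_\infty$. By (5.1), the estimates (5.2) hold for $\tilde p^\circ$ and $\tilde q^\circ$ with $e\Delta(T)$ in place of $e$.

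For $t\le3T/4$, we have $|\tilde P|\le C\Delta(3T/4)$. The sources of $\tilde P$ lie in $x\le W-\sigma s$. Those with $s\ge3T/4$ have an exponentially small effect on the region $x\ge-T/8$, $t\le T$. In that region, therefore,
$$|\tilde P|\le C\Delta(3T/4)+C\exp(-T/C)\Delta(T).$$
Put $Z=\Delta(3T/4)+(e+\exp(-T/C))\Delta(T)$. Then $|\tilde p|\le CZ$ for $x\ge-W$. Interior estimates give
$$|\tilde p_x|\le CZ\big((1+t)^{-1/2}+x^{-1}\big)\qquad(x\ge W+1).$$

Subtract the two identities (5.5) at the right shock, with $D=W+1$. By (5.2)–(5.4), the difference of the quadratic sources is at most $CZ((1+s)^{-1}+y^{-2})$ for $y\le2s$. For $y\ge2s$ it is at most $CZ\exp(-y/8)$.

The term $(1+s)^{-1}$ is a superposition of bounded sources on the rays $y=\xi s$. The other terms are integrable superpositions of sources on lines of constant $y$. Step 1 thus gives $|\tilde q|\le\|\tilde\jmath\|_\infty+CZ$.

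At the left shock, (5.5) gives $|\tilde p|\le C\sup|\tilde q|+Ce\Delta(T)$. For small $e$ and large $T$, we can absorb the terms containing $\Delta(T)$:
$$\Delta(T)\le C\|\tilde\jmath\|_\infty+C\Delta(3T/4).$$
Iteration proves (2.2). ∎

### 5.4. Proof of Proposition 3.1

(i) Let $\mathcal B$ be the set of $z\in[-5,3/2]\setminus[0,1]$ with $-2\le F(z)<0$. It consists of three intervals, on which $|F'|\ge4$. Every point of $[-5,3/2]\setminus\mathcal B$ reaches $[0,1]$ in at most two steps.

Restricting a density to $\mathcal B$ and pushing it forward multiplies its supremum by at most $3/4$. It multiplies the variation by at most a constant. Hence the mass that stays in $\mathcal B$ for more than $30\log n$ steps is $o(1)$.

Split the remaining mass according to the time at which it leaves $\mathcal B$. From each piece, discard the $n^{-10}$-neighbourhood of $z_*$, which again loses mass $o(1)$. After $O(\log n)$ steps we obtain $O(\log n)$ pieces supported in $[0,1]$, whose densities have variation at most $n^C$.

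The substitution $z=\sin^2(\pi\zeta/2)$ transforms $F$ into the tent map and $\mu$ into Lebesgue measure. It preserves the polynomial bound on the variation. The transfer operator of the tent map halves the variation on $(0,1)$. Since at least $n/2$ steps remain, each piece ends within $2^{-n/2}n^C$ of its mass times $\mu$.

(ii) Translating $\mu$ by $r$ changes it by at most $C\sqrt{|r|}$ in total variation. Since $F_*\mu=\mu$, consecutive terms in (1.7) differ by at most $C|j(R^{-n}s)|^{1/2}$. The sequence $R^{-n}s$ meets the interior of each $I_k$ at most once, and $|j|\le16^{-k}$ there. This proves convergence and the bound.

All the measures are supported in $[-5,3/2]$, where $F$ has only two critical points. They are therefore absolutely continuous, and so is their limit. ∎

### 5.5. Proof of Proposition 4.1

Suppose that $u=L_w(v,w)$ and $G=M_w(v,w)$, where $L$ is strictly convex in $w\in\mathbb R^2$ and
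$$M_{v_i}=\gamma_i'(v_i)L_{v_i},\qquad i=1,2.\tag{5.12}$$
Put $\eta=w\cdot u-L$ and $\Psi=w\cdot G-M$. Along smooth inviscid solutions,
$$\eta_t+\Psi_x=-\sum_iL_{v_i}\big(\partial_tv_i+\gamma_i'\partial_xv_i\big)=0.$$
So $\eta$ is an entropy, strictly convex in $u$. Adding a large multiple of the entropy $|v|^2$ makes it strictly convex in $(v,u)$ on compact sets. It therefore suffices to realize a flux close to $G_0$ in this form.

On $\mathcal O$, the regions $v_1>0.55$ and $v_2<0.45$ are disjoint, so $\alpha\beta=0$. For frozen $v$, the functions $p+R\alpha q$ and $q+\beta F(p)$ are Riemann invariants of $G_0$, with speeds $1$ and $-1$. This gives the entropy pair
$$\eta_0=\tfrac A2(p+R\alpha q)^2+\tfrac12(q+\beta F)^2,\qquad\Psi_0=\tfrac A2(p+R\alpha q)^2-\tfrac12(q+\beta F)^2.$$
For large $A$, the function $\eta_0$ is uniformly convex on $|u|\le5\rho$.

With $w=\nabla_u\eta_0$, put $L^0=w\cdot u-\eta_0$ and $M^0=w\cdot G_0-\Psi_0$. Then $L^0_w=u$ and $M^0_w=G_0$. Extend $L^0,M^0$ to all $w$ by a cutoff in $u$ that equals one on $|u|\le4\rho$. They depend on $v$ only through $\alpha$ and $\beta$, so the two regions can be treated separately. Write $v$ for the relevant $v_i$.

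Let $\gamma^0=s_iv+\kappa v(v-1)$ and $\Lambda=M^0_v-(\gamma^0)'L^0_v$. Choose a smooth $0\le\zeta\le1$, supported inside the interval specified in (c), that equals one on the interval where $\alpha$, respectively $\beta$, varies. Define
$$\gamma=\gamma^0+\frac\kappa N\zeta\sin Nv,\qquad L=L^0+\frac2{\kappa N}\Lambda\sin Nv+\zeta(v)\,\omega_N(w),$$
$$M=M^0(\tfrac12,w)+\int_{1/2}^v\gamma'L_v\,dv.$$
Then (5.12) holds, and (b) holds for large $N$.

The non-oscillating part of $\gamma'L_v$, apart from the $\omega_N$ term, is $(\gamma^0)'L_v^0+\Lambda=M_v^0$. Integration by parts gives
$$M-M^0=O(N^{-1})+\omega_N(w)\int_{1/2}^v\gamma'\zeta'\,dv,$$
with any fixed number of $w$-derivatives. Beyond the support of $\zeta$, both terms are independent of $v$, and the integral equals $\pm2\kappa\int\zeta+O(N^{-1})$. We can thus choose $\omega_N=O(N^{-1})$ so that $M=M^0$ there.

Now $L-L^0$ and $M-M^0$ are $O(N^{-1})$, together with their $w$-derivatives, and they vanish for $v$ outside the interval in (c). Their gradients vanish at $w=0$, because those of $L^0$ and $M^0$ do. Hence
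$$E=M_w\circ(L_w)^{-1}-G_0$$
is defined on $|u|\le3\rho$ and is $O(N^{-1})$ in $C^1_u$. After a cutoff outside $|u|\le2\rho$, it satisfies (c) for large $N$.

Finally, $D\Phi$ is block triangular, and $D_uG_0$ has eigenvalues $\pm1$. For large $N$, the four eigenvalues of $D\Phi$ are real and lie within $3\kappa$ of $-1,-\sigma,0,1$ respectively. They are therefore distinct. ∎

### 5.6. Proof of Theorem 1.1

Take $\rho,\delta_0,e_0$ from Section 2 and the system from Proposition 4.1 with $e=e_0$. Let $k_0$ be large enough that (1.6) is admissible. By scaling, all $U^\varepsilon$ lie in the compact set $\{0\le v_1\le v_2\le1,\ |u|\le\rho\}\subset\mathcal O$.

In the original variables, Proposition 2.2 gives a function $z^\varepsilon$ with
$$z^\varepsilon(Rt)=F(z^\varepsilon(t))+j(t)+O\big((\varepsilon/t)^{1/10}\big).\tag{5.13}$$
Given a small $\varepsilon$, choose $k$ such that $t_k^4<\varepsilon\le t_k^2$.

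**Reduction to the exact recursion.** Let $\hat z^\varepsilon$ correspond to the datum obtained by keeping only the terms of (1.6) with index greater than $k$. The two data agree for $x\le t_k$.

By (2.3) and (1.4), we have $z^\varepsilon-\hat z^\varepsilon=O(t_k^{1/10})$ on $R^{-n_1}I_k$, for a sufficiently large fixed $n_1$. Applying (5.13) $n_1$ times gives the same bound on $I_k$. The function $\hat z^\varepsilon$ does not depend on the coefficients $\theta_{k,i}$.

For $s\in I_k$, define
$$Y_1(s)=F(\hat z^\varepsilon(s))+j(s),\qquad Y_{n+1}(s)=F(Y_n(s))+j(R^ns).$$
As long as $R^ns$ stays bounded, (5.13) and $m\le R^{1/20}$ give
$$|z^\varepsilon(R^ns)-Y_n(s)|\le Cm^nt_k^{1/10}\le Ct_k^{1/20}.\tag{5.14}$$

**Convergence to equilibrium.** Condition on all coefficients except those with index $k$. Outside a fraction $o(1)$ of $I_k$, the relevant bump satisfies $\psi_{k,i}(s)\ge1/k$. At such points, $Y_1(s)$ has a density supported in $[-4,3/2]$, of variation at most $Ck16^k$.

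The next $2^{k-1}-1$ steps contain no forcing. By Proposition 3.1(i), the law of $Y_{2^{k-1}}(s)$ is therefore $o(1)$-close to $\mu$ in total variation. Later steps do not increase this distance. By Proposition 3.1(ii), the law of $Y_n(s)$ is $o(1)$-close to $\mu_t$ for $t=R^ns$ in any compact subset of $(0,\infty)$.

**Concentration.** Fix a continuous function $\Xi$ and an interval $J\subset[R^{n_0},R^{n_0+1}]$, with $n_0\in\mathbb Z$. Put $n=n_0+2^k$. Conditionally, the integral
$$\int_J\Xi\big(Y_n(R^{-n}t)\big)\,dt$$
is a sum of $4^k$ independent terms, one for each cell, each of size $O(4^{-k})$. Its mean is $\int_J\langle\mu_t,\Xi\rangle\,dt+o(1)$. By Hoeffding's inequality [10], it deviates from its mean by more than $\delta$ with probability at most $2\exp(-c\delta^24^k)$.

Choose a net $\mathcal E_k\subset(t_k^4,t_k^2]$ with spacing $t_k^{4C_*+1}$ in $\log\varepsilon$. It has at most $\exp(C2^k)$ points, so the probabilities are summable over $\mathcal E=\bigcup_k\mathcal E_k$. Apply the Borel–Cantelli lemma and (5.14) to countable dense families of $J$ and $\Xi$. Almost surely, $z^\varepsilon$ generates $(\mu_t)$ as $\varepsilon\to0$ along $\mathcal E$.

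The variables $t-x$ and $R(t+x)$ are independent coordinates. By Fubini's theorem, the pair $\big(z^\varepsilon(t-x),\,z^\varepsilon(R(t+x))\big)$ generates $\mu_{t-x}\otimes\mu_{R(t+x)}$. The bounds of Section 5.1 show that $v^\varepsilon$ converges pointwise away from the shocks. Proposition 2.2 then shows that $U^\varepsilon$ generates $\nu$ along $\mathcal E$.

**All viscosities.** For general $\varepsilon$, take the nearest $\varepsilon'\in\mathcal E_k$ and put $\lambda=\varepsilon'/\varepsilon$. Admissibility gives
$$\|j(\varepsilon\,\cdot)-j(\varepsilon'\,\cdot)\|_\infty\le|\log\lambda|.$$
By (2.2), for bounded $t$,
$$|U^\varepsilon(t,x)-U^{\varepsilon'}(\lambda t,\lambda x)|\le C\varepsilon^{-C_*}|\log\lambda|\le Ct_k.$$
Since $\lambda\to1$, this proves (i). Part (ii) and the limit $k_0\to\infty$ follow from Proposition 3.1(ii).

**The weak limit.** Let $\bar U=\langle\nu,\mathrm{id}\rangle$. Passing to the limit in (1.1) gives $\bar U_t+\langle\nu,\Phi\rangle_x=0$. If $\bar U$ were a weak solution, then $\langle\nu,\Phi\rangle-\Phi(\bar U)$ would be independent of $x$.

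The last component of this difference vanishes for $x<0$. For $0<x<t$ it equals
$$2F\big(\langle\mu_{t-x},z\rangle\big)-2\langle\mu_{t-x},F\rangle.$$
As $x\uparrow t$, we have $\mu_{t-x}\to\mu$. Since $\langle\mu,F\rangle=\langle\mu,z\rangle=1/2$, the expression tends to $2F(1/2)-1=1$. This contradiction proves (iii). ∎
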